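\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}^1}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Tor}{\mathcal{I}}
\newcommand{\Hyp}{\mathcal{H}}

\begin{document}

\title[Inequivalent Lefschetz Fibrations]{Inequivalent Lefschetz Fibrations\\
on Simply Connected 4-Manifolds,\\ and Fibrations Without Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 4$ we construct a simply connected $4$-manifold that carries infinitely many pairwise inequivalent genus $g$ Lefschetz fibrations over $S^2$. They arise by winding a pair of branch points around a loop in a double fibre before that fibre is split into nodal ones. We also use double fibres to construct, for every $g\geq 3$, a genus $g$ Lefschetz fibration over $S^2$ that has no section.
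\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two questions about Lefschetz fibrations over the $2$-sphere. The first goes back to Smith \cite{smith}, and asks how far a fibration is determined by its genus and the diffeomorphism type of its total space. The second asks whether a section always exists (see \cite{auroux}, \cite{ks} and \cite{bkm}). We prove the following.

\begin{theorem}\label{thm:main}
For every $g\geq 4$ there is a simply connected minimal complex projective surface whose underlying smooth manifold admits infinitely many homotopic, pairwise inequivalent Lefschetz fibrations of genus $g$. If $g$ is even, the rational surface $\cp\#(2g+7)\cpb$ admits such a family as well.
\end{theorem}

\begin{theorem}\label{thm:section}
For every $g\geq 3$ there is a genus $g$ Lefschetz fibration over $S^2$ that has no continuous section. For odd $g$, its total space is $\cp\#(2g+7)\cpb$ and its fibre class is divisible by $2$. For even $g$, its total space is $(T^2\times S^2)\#(2g-2)\cpb$.
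\end{theorem}

Arbitrarily large finite collections of inequivalent fibrations on one manifold were found by Park and Yun \cite{py} and by Baykur \cite{baykur}. The only infinite collections known to us are those of Lee and Serv\'an \cite{ls}, which have even genus and live on blow-ups of irrational ruled surfaces. In the simply connected case they obtain infinitely many inequivalent fibrations with \emph{homeomorphic} total spaces, and leave the diffeomorphism types open. They also ask whether there is an infinite family of odd genus with diffeomorphic total spaces \cite[Question 1.13]{ls}. Theorem~\ref{thm:main} settles the simply connected case and answers this question. As for sections, there are examples without them over bases of positive genus \cite{bkm} and among achiral fibrations over $S^2$ \cite{gompf}. We know of no earlier example among Lefschetz fibrations over $S^2$.

The construction behind Theorem~\ref{thm:main} resembles that of Etg\"u and Park \cite{ep}, who build on the braiding construction of Fintushel and Stern \cite{fs}. They insert the product of a circle and a braid into a neck of a $4$-manifold. The braid winds $q$ times in a direction that homology does not see, and $q$ is recovered as the divisibility of an invariant. They also observe that the winding can be pulled off when the neck is filled in trivially. We wind a pair of branch points in the neck around a double fibre. The winding can be pulled off through the double fibre, so the manifold does not change. Once that fibre has been split into nodal ones, the winding is recorded in the monodromy, and $q$ again appears as a divisibility.

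Partial conjugation by Torelli elements, and the use of the Johnson homomorphism to detect it, are due in this setting to Lee and Serv\'an. Our additional point is that the twisting can be done inside a fixed neighbourhood of one curve. Splittings of double fibres go back to Matsumoto \cite{matsumoto}; see also \cite{korkmaz}, \cite{gurtas} and \cite{takamura}.

Section~\ref{sec:double} describes double fibres and their splittings. The fibrations of Theorem~\ref{thm:main} are constructed in Section~\ref{sec:family} and distinguished in Section~\ref{sec:johnson}. Section~\ref{sec:sections} proves Theorem~\ref{thm:section}, which needs the splittings but not the winding, and shows that a fibre class can be divisible by any given integer. Throughout, a Lefschetz fibration has base $S^2$ and connected fibres, is injective on its critical set, and has no sphere of square $-1$ in a fibre. Fibrations $f,f'$ are \emph{equivalent} if $f'\circ\Phi=\phi\circ f$ for some diffeomorphisms $\Phi$ and $\phi$. Homology has integer coefficients.

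\section{Double Fibres}\label{sec:double}

We first recall a standard perturbation. Suppose that a map from an oriented $4$-manifold to a surface has finitely many critical points, and is holomorphic near each of them in orientation preserving charts. Add a small generic affine function, multiplied by a cutoff, near each of these points. Then all critical points become nondegenerate, and a further such change separates the critical values. We call this \emph{Morsification}.

Fix integers $h,m\geq1$ and real numbers $0<\lambda_1<\dots<\lambda_{2h+1}$. Let $Y$ be the smooth projective curve of genus $h$ given by
\[
v^2=\prod_{i=1}^{2h+1}(u-\lambda_i),
\]
and let $\infty\in Y$ be the double pole of $u$. Let $L$ be the total space of $\mathcal O_Y(-m\infty)$, with $Y$ as its zero section. The section $1$ of $\mathcal O_Y(m\infty)$ defines a fibrewise linear function $x\colon L\to\cc$. Choose a polynomial $P$ of degree $m$ with simple roots, none equal to any $\lambda_i$. When $m=1$ we always take $P(u)=u$. Then
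\[
t=P(u)\,x^2
\]
is a holomorphic function on $L$. It vanishes doubly along $Y$ and simply along the $2m$ fibres over the zeros of $P(u)$. Its critical set is $Y$.

\begin{lemma}\label{lem:critical}
For $\epsilon\neq0$ the function $t+\epsilon x$ has finitely many critical points, and they tend to $Y$ as $\epsilon\to0$. If $m=1$, there are $2h+2$ of them, and they are nondegenerate and have distinct critical values.
\end{lemma}

\begin{proof}
Over $Y\setminus\{\infty\}$ the function $x$ is a fibre coordinate. A point there is critical exactly when $2P(u)x=-\epsilon$ and the differential of $P(u)$ on $Y$ vanishes. This gives finitely many points, with $x$ proportional to $\epsilon$. Near $\infty$, choose a coordinate $w$ with $P(u)=w^{-2m}$. Then $\xi=x/w^m$ is a fibre coordinate and
\[
t+\epsilon x=\xi^2+\epsilon w^m\xi .
\]
The only critical point with $w=0$ is $(w,\xi)=(0,0)$.

If $m=1$, this last point is nondegenerate and has critical value $0$. The other critical points lie over the Weierstrass points $u=\lambda_i$, at $x=-\epsilon/2\lambda_i$. Since $u$ has simple critical points, the Hessian there is diagonal with nonzero entries. The critical values are $-\epsilon^2/4\lambda_i$.
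\end{proof}

\begin{definition}
A \emph{splitting} of $t$ is a function $t+\epsilon\chi x$, where $\chi$ is a compactly supported cutoff equal to $1$ near $Y$, and $\epsilon\neq0$ is sufficiently small.
\end{definition}

The support of $\chi$ may be taken in any given neighbourhood of $Y$. Since $t$ is a submersion away from $Y$, the critical points of a splitting are exactly those of Lemma~\ref{lem:critical}, and they lie where $\chi=1$.

Now let $\eta$ be a holomorphic involution of a closed curve $C$, with $2m>0$ fixed points and a quotient of genus $h\geq1$. Let $D\subset\cc$ be a disc centred at $0$, with coordinate $z$. We write $N(\eta)$ for the minimal resolution of $(C\times D)/(\eta,-1)$. The zero fibre of the function $z^2$ on $N(\eta)$ consists of the curve $C/\eta$, with multiplicity two, and $2m$ disjoint spheres of square $-2$.

\begin{lemma}\label{lem:involution}
After a change in a compact subset of the interior of $N(\eta)$, the function $z^2$ becomes a Lefschetz fibration over a disc.
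\end{lemma}

\begin{proof}
Complete the curve $\{t=1\}\subset L$ to a double cover $C'\to Y$. It is branched at $2m$ points, and its covering involution $\eta'$ is multiplication by $-1$. Away from the branch points, scalar multiplication $(c,z)\mapsto zc$ identifies $(C'\times\cc)/(\eta',-1)$ with $L$, and $z^2$ with $t$. Near a branch point there are coordinates with $t=w\xi^2$, in which this map is $(c,z)\mapsto(w,\xi)=(c^2,z/c)$. This is one of the two standard charts on the resolution of the node $\cc^2/\pm1$. Hence a neighbourhood of $C'/\eta'$ in $N(\eta')$ is a neighbourhood of $Y$ in $L$.

Orientation preserving involutions with the same quotient genus and the same positive number of fixed points are conjugate. We may therefore choose an orientation preserving diffeomorphism $C\to C'$ that conjugates $\eta$ to $\eta'$ and is holomorphic near the fixed points. It identifies $N(\eta)$ with $N(\eta')$ and respects $z^2$. Now take a splitting and Morsify it.

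Finally, $N(\eta)$ retracts onto its central fibre. As $h\geq1$, every spherical class lies in the span of the disjoint $(-2)$-spheres, so it has even square. Thus no fibre contains a sphere of square $-1$.
\end{proof}

\section{Family of Homotopic Lefschetz Fibrations}\label{sec:family}

Fix $h\geq2$, $l\geq0$ and an odd integer $k\geq1$. Put $n=2h+1$ and $g=2h+l$. For generic nonzero constants $x_j$ and $t_j$, let $B\subset\pp\times\pp$ be the curve defined by
\begin{equation}\label{eq:branch}
b(x,t)=\prod_{i=1}^{n}(t-\lambda_ix^2)\,\prod_{j=1}^{2l}(x-x_j)\,\prod_{j=1}^{k}(t-t_j).
\end{equation}
Its bidegree $(2g+2,\,n+k)$ is even. Apart from the points $(0,0)$ and $(\infty,\infty)$, its singularities are nodes. Let $X$ be the minimal resolution of the double cover $y^2=b(x,t)$, and let $\iota$ be the covering involution. The general fibre of $t\colon X\to\pp$ has genus $g$, and $\iota$ restricts to its hyperelliptic involution.

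Near $(0,0)$ we can absorb a unit into $y$, so that the double cover becomes $y^2=\prod(t-\lambda_ix^2)$. Take $m=1$ in Section~\ref{sec:double}. The functions
\[
x,\qquad t=ux^2,\qquad y=vx^n
\]
map $L$ onto this surface, contracting $Y$ and restricting to an isomorphism elsewhere. So a neighbourhood of the exceptional curve in $X$ is a neighbourhood of $Y$ in $L$, and the two meanings of $x$ and of $t$ agree. The same description holds at $(\infty,\infty)$, in the coordinates $1/x$ and $1/t$.

\begin{lemma}\label{lem:X}
The surface $X$ is simply connected. If $l=0$ and $k=1$, it is diffeomorphic to $\cp\#(2g+7)\cpb$.
\end{lemma}

\begin{proof}
Every fibre of $t$ has a reduced component, so the fundamental group of a general fibre surjects onto $\pi_1(X)$ \cite[Lemma 1.5]{nori}. The fibre over $t_1$ is a tree of $2g+3$ spheres. It has a simply connected neighbourhood, which contains a general fibre. Hence $\pi_1(X)=1$.

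Let $l=0$ and $k=1$. In terms of $u=t/x^2$ and $v=y/x^n$, the equation of the double cover is $v^2=(ux^2-t_1)\prod(u-\lambda_i)$. This is a conic over $\cc(u)$, so $X$ is rational. The singular fibres of $t$ lie over $0$, $\infty$ and $t_1$. Each of the first two consists of a genus $h$ curve with two spheres attached. The Euler characteristics of the three fibres exceed that of a general fibre by $g+2$, $g+2$ and $4g+2$. Therefore $e(X)=4-4g+6g+6=2g+10$.
\end{proof}

Let $N\subset X$ be a small closed disc bundle around the exceptional curve $Y$ over $(0,0)$. Let $\alpha\subset Y$ be the preimage under $u$ of the ray $[-\infty,0]$. It is an arc that joins the two zeros of $u$ and passes through $\infty$. Removing an open disc neighbourhood of $\alpha$ from $Y$ leaves a surface $Y_0$ of genus $h$ with one boundary component. Over $Y\setminus\alpha$ the function $\xi=\sqrt u\,x$ is a fibre coordinate, so
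\begin{equation}\label{eq:product}
L|_{Y_0}=Y_0\times\cc,\qquad t=\xi^2 .
\end{equation}
Choose $\delta>0$, and put $D=\{|t|\leq\delta\}$, $V=t^{-1}(D)$ and $\Sigma=t^{-1}(\delta)$. We take $\delta$ so small that the following hold:
\begin{itemize}
\item $0$ is the only critical value of $t$ in $D$;
\item the fibres over $D$ are transverse to $\partial N$;
\item $Y_0\times\{|\xi|^2\leq\delta\}$ lies in the interior of $N$.
\end{itemize}

\begin{lemma}\label{lem:f0}
The smooth manifold $X$ has a genus $g$ Lefschetz fibration $f_0$ with the following properties.
\begin{enumerate}
\item We have $f_0^{-1}(D)=V$. On $V$, the map $f_0$ is a splitting of $t$ whose cutoff is supported in the interior of $V\cap N$.
\item The monodromy of $f_0$ commutes with the class of $\iota|_\Sigma$.
\item Some loop outside the interior of $D$ has monodromy $\iota|_\Sigma$.
\end{enumerate}
If $k\geq3$, then $X$ is minimal.
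\end{lemma}

\begin{proof}
The nodes of $B$ lie over finitely many values of $t$, none of them $0$ or $\infty$. Over all other values in $\cc\setminus\{0\}$, the curve $B$ is transverse to the fibres. Choose a cutoff $\chi(t)$ that is supported in small discs around these values and equals $1$ near them. Choose a polynomial $Q(x)$ of degree $2g+2$ that vanishes at no node. For small $\epsilon\neq0$, the curve
\[
B'=\{b(x,t)+\epsilon\chi(t)Q(x)=0\}
\]
is obtained from $B$ by smoothing the nodes. The smoothing and the resolution of a surface node are diffeomorphic \cite{atiyah}. Hence the double cover branched along $B'$, resolved over $(0,0)$ and $(\infty,\infty)$, is diffeomorphic to $X$. We use this model from now on. It is unchanged over $D$.

The curve $B'$ contains no fibre, because such a fibre would have to pass through one of the smoothed nodes. Over $\cc\setminus\{0\}$, its tangencies with the fibres occur where $\chi=1$ and $B'$ is holomorphic, so there are finitely many. Near each of them the double cover has coordinates $x,y$ in which $t=y^2+\gamma(x)$. Morsify using affine functions of $x$, and split the fibres over $0$ and $\infty$. Take all cutoffs to be $\iota$-invariant. The resulting map $f_0$ is $\iota$-invariant and satisfies (1) and (2). Around the boundary of the small disc at $t_1$ nothing has changed, and the factor $t-t_1$ in \eqref{eq:branch} gives the monodromy $y\mapsto-y$. This proves (3).

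All but two of the critical points lie over smooth points of the branch curve. Their vanishing cycles double cover arcs between branch points, so they are nonseparating. Each of the other two critical fibres has components of genus $h$ and $g-h$. Thus no fibre contains a sphere of square $-1$.

If $k\geq3$, join the small discs at $t_1$ and $t_2$ by a band. The boundary of the resulting disc has monodromy $\iota^2=1$. So $f_0$ is a fibre sum of two nontrivial relatively minimal Lefschetz fibrations, and such a sum is minimal by Usher's theorem \cite{usher}.
\end{proof}

We now introduce the winding. Let $a,a'\subset Y_0$ be disjoint nonseparating curves that bound a pair of pants together with $\partial Y_0$. They also bound a subsurface $S\subset Y_0$ of genus $h-1\geq1$. Let $\psi=T_aT_{a'}^{-1}$, where $T$ denotes a Dehn twist. This map drags the disc $Y\setminus Y_0$, with the two zeros of $u$ inside it, once around a loop parallel to $a$. In the coordinates \eqref{eq:product}, put
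\[
\Psi(p,\xi)=(\psi(p),\xi),\qquad p\in Y_0,\quad|\xi|^2\leq\delta .
\]
Extending by the identity gives an orientation preserving diffeomorphism $\Psi$ of $V$ with $t\circ\Psi=t$.

\begin{definition}
For $q\geq0$, let $f_q\colon X\to S^2$ be equal to $f_0\circ\Psi^q$ on $V$, and to $f_0$ outside $V$.
\end{definition}

The surface $\Sigma$ contains two disjoint copies $Y^\pm=Y_0\times\{\pm\sqrt\delta\}$ of $Y_0$. We mark curves and homology classes in these copies with the superscripts $\pm$. The restriction of $\Psi$ to $\Sigma$ is
\begin{equation}\label{eq:phi}
\varphi=T_{a^+}T_{a'^+}^{-1}\;T_{a^-}T_{a'^-}^{-1}.
\end{equation}
Let $c_1,\dots,c_{2h+2}\subset\Sigma$ be vanishing cycles for $f_0|_V$, and let $G_{\rm out}$ be the monodromy group of $f_0$ over the complement of the interior of $D$.

\begin{lemma}\label{lem:fq}
The maps $f_q$ are homotopic Lefschetz fibrations of genus $g$ on $X$. The monodromy group $G_q$ of $f_q$ is generated by $G_{\rm out}$ and the elements $\varphi^{-q}T_{c_i}\varphi^q$.
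\end{lemma}

\begin{proof}
Near $\partial V$ we have $f_0=t=t\circ\Psi^q$, so $f_q$ is smooth. Over $D$, the map $\Psi^q$ is an isomorphism from $f_q$ to $f_0$. Hence $f_q$ is a Lefschetz fibration, and its vanishing cycles over $D$ are the curves $\varphi^{-q}(c_i)$. The maps $f_q$ agree outside $V$ and take $V$ into a disc, so they are homotopic.
\end{proof}

\begin{remark}
In the neck $\delta/2\leq|t|\leq\delta$, the part of $X$ near $Y$ double covers the product of an annulus and the complement in $Y$ of two small discs. Regluing by $\psi^q$ turns the two missing tubes into neighbourhoods of $S^1\times\beta_q$, where $\beta_q$ is a two-strand braid in $Y$ that winds $q$ times along $a$. This is the analogue of the tori in \cite{ep}.
\end{remark}

\section{Non-Equivalence: The Johnson Homomorphism}\label{sec:johnson}

We shall distinguish the fibrations $f_q$ by the part of their monodromy that acts trivially on homology. Let $H=H_1(\Sigma)$, let $\omega\in\Lambda^2H$ be the symplectic class, and let $\Tor$ be the Torelli group of $\Sigma$. Put
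\[
A=\Lambda^3H/(H\wedge\omega).
\]
This is a free abelian group. We need two properties of the Johnson homomorphism $\tau\colon\Tor\to A$ (see \cite{johnson} or \cite[\S6.6]{fm}). First, $\tau(\theta\gamma\theta^{-1})=\theta\cdot\tau(\gamma)$ for every mapping class $\theta$, and the same holds up to sign if $\theta$ reverses orientation. Second, suppose that nonseparating curves $e,e'$ bound a subsurface with a maximal symplectic system $e_i,e_i^*$. Then
\[
\tau(T_eT_{e'}^{-1})=\pm\Big(\sum_i e_i\wedge e_i^*\Big)\wedge[e].
\]

\begin{definition}
Let $f$ be a genus $g$ Lefschetz fibration with monodromy group $G$. We define $d(f)$ to be the largest integer $d$ with $\tau(G\cap\Tor)\subset dA$. If $\tau(G\cap\Tor)=0$, we put $d(f)=0$.
\end{definition}

Equivalent fibrations have monodromy groups that are conjugate by a diffeomorphism of the fibre. By the first property of $\tau$, they have the same value of $d$.

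There is an orthogonal splitting $H=H^+\oplus H^-\oplus H^0$, where $H^\pm=H_1(Y^\pm)\cong H_1(Y)$. By \eqref{eq:phi} we have $\varphi\in\Tor$. After a choice of orientation of $a$, its image $\nu=\tau(\varphi)$ is represented by
\begin{equation}\label{eq:nu}
(\omega_S\wedge[a])^++(\omega_S\wedge[a])^- ,
\end{equation}
where $\omega_S\in\Lambda^2H_1(Y)$ is formed from a maximal symplectic system in $S$.

\begin{lemma}\label{lem:moves}
For some $i$ we have $T_{c_i}\cdot\nu\neq\nu$ in $A$.
\end{lemma}

\begin{proof}
Over $D$, the map $f_0$ is a submersion outside $N$ and along $\partial N$. We may therefore take the $c_i$ in $\Sigma\cap N$, bounding thimbles in $N$. In particular they map to zero in $H_1(N)=H_1(Y)$. The rest of $\Sigma\cap N$, after $Y^+$ and $Y^-$ are removed, lies over the disc $Y\setminus Y_0$. It follows that
\[
[c_i]=z_i^+-z_i^-+z_i^0,\qquad z_i\in H_1(Y),\quad z_i^0\in H^0 .
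\]
By \eqref{eq:product}, the monodromy around $\partial D$ exchanges $Y^+$ and $Y^-$, so it does not fix $[a^+]$. This monodromy is a product of the twists $T_{c_i}$. Hence $z_i\cdot[a]\neq0$ for some $i$. Write $c=[c_i]$ and $z=z_i$ for such an index.

Let $\lrcorner$ denote contraction by means of the intersection form, and put $\beta=z\,\lrcorner\,(\omega_S\wedge[a])$. Then $\beta$ is the sum of $\pm(z\cdot[a])\,\omega_S$ and a term divisible by $[a]$, so $\beta\neq0$. Also $z\,\lrcorner\,\beta=0$. By \eqref{eq:nu} and the formula for a transvection, $T_{c_i}\cdot\nu-\nu$ is represented by
\[
\pm\,c\wedge(\beta^+-\beta^-).
\]
The component of this element in the summand $H^+\otimes\Lambda^2H^-$ of $\Lambda^3H$ is $\pm z^+\otimes\beta^-$, which is nonzero. For $e\in H$, the corresponding component of $e\wedge\omega$ is $e^+\otimes\omega_Y^-$, where $\omega_Y$ is the symplectic class of $Y$. If the two were equal, $\beta$ would be a nonzero rational multiple of $\omega_Y$. This is impossible, because $z\,\lrcorner\,\omega_Y\neq0$.
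\end{proof}

\begin{theorem}\label{thm:divisibility}
We have $d(f_1)>0$, and $d(f_q)=q\,d(f_1)$ for all $q\geq0$.
\end{theorem}

\begin{proof}
Let $\Hyp$ be the centralizer of $\iota$ in the mapping class group of $\Sigma$. The involution $\iota$ acts on $H$, and hence on $A$, by $-1$. As $A$ is torsion free, equivariance gives $\tau(\Hyp\cap\Tor)=0$. We can therefore define
\[
\kappa\colon\Tor\Hyp\to A,\qquad \kappa(\gamma\theta)=\tau(\gamma)\quad(\gamma\in\Tor,\ \theta\in\Hyp).
\]
This map extends $\tau$, vanishes on $\Hyp$, and satisfies
\begin{equation}\label{eq:cocycle}
\kappa(\theta_1\theta_2)=\kappa(\theta_1)+\theta_1\cdot\kappa(\theta_2).
\end{equation}

By Lemma~\ref{lem:f0}(2), the group $G_{\rm out}$ and the twists $T_{c_i}$ lie in $\Hyp$. So $G_q\subset\Tor\Hyp$. The action on $H$ of each generator in Lemma~\ref{lem:fq} is independent of $q$. Moreover, $\kappa$ vanishes on $G_{\rm out}$, and
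\[
\kappa(\varphi^{-q}T_{c_i}\varphi^q)=q\,(T_{c_i}\cdot\nu-\nu).
\]
Take any word in these generators, and let $R_q$ be its value in $G_q$. Whether $R_q$ lies in $\Tor$ does not depend on $q$, and \eqref{eq:cocycle} gives $\kappa(R_q)=q\,\kappa(R_1)$. Thus
\[
\tau(G_q\cap\Tor)=q\,\tau(G_1\cap\Tor).
\]

It remains to show that $\tau(G_1\cap\Tor)\neq0$. Let $\theta=\varphi^{-1}T_{c_i}\varphi\in G_1$, with $i$ as in Lemma~\ref{lem:moves}. Then $\kappa(\theta)\neq0$. By Lemma~\ref{lem:f0}(3) we have $\iota\in G_1$. The commutator $\theta\iota\theta^{-1}\iota^{-1}$ therefore lies in $G_1\cap\Tor$, and by \eqref{eq:cocycle}
\[
\tau(\theta\iota\theta^{-1}\iota^{-1})=\kappa(\theta)-\theta\cdot\kappa(\theta^{-1})=2\kappa(\theta)\neq0.\qedhere
\]
\end{proof}

\begin{corollary}
The Lefschetz fibrations $\{f_q\}_{q\geq0}$ on $X$ are pairwise inequivalent. In fact, no two of their monodromy groups are conjugate.
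\end{corollary}

\begin{proof}
The integers $d(f_q)$ are distinct, and they depend only on the conjugacy classes of the groups $G_q$.
\end{proof}

For any $g\geq4$, the choice $(h,l,k)=(2,g-4,3)$ gives a simply connected minimal surface, by Lemmas~\ref{lem:X} and~\ref{lem:f0}. For even $g\geq4$, the choice $(h,l,k)=(g/2,0,1)$ gives $\cp\#(2g+7)\cpb$. Theorem~\ref{thm:main} is now proved.

\section{Fibrations Without Sections}\label{sec:sections}

A section has intersection number $1$ with the fibre class $[F]$. We now assemble three double fibres in such a way that every sphere has even intersection number with $[F]$.

\begin{proof}[Proof of Theorem~\ref{thm:section}]
Let $\Gamma=\{1,\eta_1,\eta_2,\eta_3\}$ be the Klein four-group, acting on $\pp$ by $z\mapsto\pm z^{\pm1}$. Let $Z$ be a curve of genus $g_0$, and choose
\[
(g_0;m_1,m_2,m_3)=
\begin{cases}
(0;\,2,\,2,\,g-1)&\text{if $g$ is odd,}\\
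(1;\,1,\,1,\,g-3)&\text{if $g$ is even.}
\end{cases}
\]
The $m_i$ are positive and have the same parity, so $\eta_1^{m_1}\eta_2^{m_2}\eta_3^{m_3}=1$. Hence there is a connected $\Gamma$-cover $C\to Z$ with $m_i$ branch points of local monodromy $\eta_i$, for each $i$. Put $M=m_1+m_2+m_3$. By the Riemann--Hurwitz formula, $C$ has genus $4g_0-3+M=g$. The involution $\eta_i$ has $2m_i$ fixed points on $C$. Its quotient is a double cover of $Z$ branched at $M-m_i$ points, so it has positive genus.

The singularities of $(C\times\pp)/\Gamma$ are nodes. Let $W$ be its minimal resolution, and consider the projections
\[
f\colon W\to\pp/\Gamma\cong S^2,\qquad p\colon W\to C/\Gamma=Z .
\]
The map $f$ has general fibre $F\cong C$ and three singular fibres, with neighbourhoods $N(\eta_1)$, $N(\eta_2)$ and $N(\eta_3)$. By Lemma~\ref{lem:involution}, we can change $f$ inside these neighbourhoods to a genus $g$ Lefschetz fibration with the same general fibre.

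The general fibre $U$ of $p$ is a sphere, and $[F]\cdot[U]=4$. Over the $j$-th branch point, the fibre of $p$ is
\begin{equation}\label{eq:conic}
[U]=2[E_j]+[R_j]+[R_j'] .
\end{equation}
Here $E_j$ is the proper transform of the image of a sphere $\{c\}\times\pp$, and $R_j,R_j'$ are the exceptional spheres of the two nodes on that image. Thus $W$ is a ruled surface over $Z$ blown up $2M$ times, which identifies it with the manifold in the theorem. The spheres $R_j$ and $R_j'$ lie in fibres of $f$, so
\[
[F]\cdot[R_j]=[F]\cdot[R_j']=0,\qquad [F]\cdot[E_j]=2 .
\]

Suppose that $g$ is even, so that $Z$ is a torus. Any continuous map $S^2\to W$ lifts to the pull-back of $W$ to the universal cover of $Z$. The second homology of this pull-back is generated by components of fibres of $p$. Every such component has even intersection number with $[F]$, so there is no section.

Suppose that $g$ is odd. The first singular fibre of $f$ consists of the curve $Y_1=C/\eta_1$, with multiplicity two, and the spheres $R_j,R_j'$ over the two branch points with monodromy $\eta_1$. Number these points $j=1,2$. By \eqref{eq:conic},
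\[
[F]=2[Y_1]+\sum_{j=1}^2\big([R_j]+[R_j']\big)=2\big([Y_1]+[U]-[E_1]-[E_2]\big).
\]
So $[F]$ is divisible by $2$, and again there is no section.
\end{proof}

The divisibility of the fibre class can also be seen directly on an abelian cover, without any splitting. The covers below are modelled on the bidouble covers of Catanese \cite{catanese}.

\begin{proposition}\label{prop:divisible}
For every $r\geq2$ there is a Lefschetz fibration over $S^2$ whose fibre class is divisible by $r$. In particular, every multisection of it has degree divisible by $r$. For $r=2$, it can be obtained from a holomorphic genus $3$ fibration with only nodal singular fibres by separating the critical values.
\end{proposition}

\begin{proof}
Let $b_1,b_2,b_3$ be general forms on $\pp\times\pp$, of degree $r$ in $x$ and degree $1$ in $t$. Their zero sets $B_i$ are smooth irreducible curves that meet transversally and have no triple point. Put
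\[
W_r=\big\{(x,t,[u_1:u_2:u_3])\ :\ [u_1^r:u_2^r:u_3^r]=[b_1:b_2:b_3]\big\}\subset\pp\times\pp\times\cp .
\]
This is a smooth surface, and the projection $\pi\colon W_r\to\pp\times\pp$ is a $(\zz/r)^2$-cover branched along $B_1\cup B_2\cup B_3$. The map $t\colon W_r\to\pp$ has connected fibres. Its critical points lie over the crossings of the $B_i$ and over their tangencies with the curves $t=\mathrm{const}$, so there are finitely many.

Let $[F]$ and $[U]$ be the classes of the fibres of $t$ and $x$ on $W_r$, and let $R=\{u_1=0\}$. Then
\[
r[R]=\pi^*[B_1]=[F]+r[U],
\]
so $[F]=r([R]-[U])$. Morsify $t$ and blow down any spheres of square $-1$ in the fibres. Neither step affects the divisibility of $[F]$.

Let $r=2$. A general fibre is a $(\zz/2)^2$-cover of $\pp$ with six branch points, so it has genus $3$. Over a tangency, which is simple, there are local coordinates in which $t$ is a constant plus $x^2+u_1^2$. Over a crossing of $B_1$ and $B_2$, the functions $u_1/u_3$ and $u_2/u_3$ are coordinates. Their squares both occur in the quadratic part of $t$, since neither curve is tangent to a fibre there. The other crossings are the same. So all critical points are already nondegenerate.
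\end{proof}

Some cases remain out of reach. Our winding needs a double curve of genus at least two, so it says nothing about finiteness in genus $2$ or $3$. The fibrations $f_q$ with $q>0$ are not hyperelliptic, so the hyperelliptic question \cite[Question 1.14]{ls} is not answered here. We also do not know whether every genus $2$ Lefschetz fibration over $S^2$ has a section. If $[F]$ is divisible by $r$, the adjunction formula shows that $r$ divides $g-1$. A genus $2$ example would therefore need an obstruction other than the divisibility of the fibre class.

\end{document}
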